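\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cU}{\mathcal U}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\fc}{\mathfrak c}
\newcommand{\ft}{\mathfrak t}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
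\newcommand{\dd}{\,\mathrm d}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\step}[1]{\par\medskip\noindent\textit{#1}}

\title{The sharp measure exponent for quenched KAM tori of cubic NLS
with a spatial white-noise potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider the Dirichlet problem on $(0,\pi)$ for
\[
 iu_t=(-\partial_x^2+\rho\dot B_x)u+\kappa|u|^2u,\qquad \rho,\kappa\ne0,
\]
where $\dot B$ is spatial white noise. Dong, Jian and Yuan showed that,
almost surely, any $b$ modes support linearly stable KAM tori for all
actions in $[\nu,2\nu]^b$ outside a set of relative measure
$O(\nu^\beta)$, $\beta<1/3$. We determine the size of the exceptional set.
It is empty if $b=1$. If $b\ge2$, its relative measure is almost surely
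\[
 \exp\bigl(-\nu^{-1/b+o(1)}\bigr),\qquad \nu\to0.
\]
The lower bound does not depend on a particular KAM scheme: for every small
$\nu$ there is a ball of actions of this size over which every uniformly
analytic deformation of the linear torus is exponentially unstable. The
main step is a lower bound for a resonant normal-form coefficient of very
high order, obtained from Lie brackets of the spatial dynamics.
\end{abstract}

\tableofcontents

\section{Introduction}
Let $B$ be a standard real Brownian motion on $[0,\pi]$ and let
$\rho,\kappa\in\R\setminus\{0\}$. This paper concerns the Dirichlet problem
\begin{equation}\label{eq:NLS}
 iu_t=Au+\kappa|u|^2u,\qquad A=-\partial_x^2+\rho\dot B_x,\qquad 0<x<\pi.
\end{equation}
Denote the eigenvalues of $A$ by $\lambda_1<\lambda_2<\cdots$ and its
normalized eigenfunctions by $\phi_n$, with $\phi_n'(0)>0$. For
$J=\{j_1<\dots<j_b\}\subset\N$, the linear equation has the invariant tori
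\[
 U^0_\xi(\theta)=\sum_{a=1}^b\sqrt{\xi_a}\,e^{-i\theta_a}\phi_{j_a},
 \qquad \xi\in\Pi_\nu=[\nu,2\nu]^b.
\]
Dong, Jian and Yuan \cite{DJY} proved that, for almost every path and every
$J$, these tori persist and are linearly stable outside a set of actions of
relative measure $O(\nu^\beta)$, for each $\beta<1/3$. We ask how large
the exceptional set really is.

The construction in \cite{DJY} follows Kuksin and P\"oschel \cite{KP}: a
quartic normal form turns the actions into parameters, to which the KAM
theorem of \cite{Poschel} applies. For the wave equation with the same
potential, a normal form of degree ten gives the bound $O(\nu^\beta)$,
$\beta<1/6$ \cite{DJYwave}. Both papers use qualitative nonresonance of
the random spectrum, and \cite{DJY} points out that its method gives no
quantitative sublevel estimates. Recent constructions of
infinite-dimensional tori for NLS on the circle \cite{BGR,BP} address a
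different question.

In finite dimensions, exponentially small bounds near a Diophantine
elliptic equilibrium are due to Delshams and Guti\'errez \cite{DG} for
maximal tori and to Jorba and Villanueva \cite{JV} for lower-dimensional
ones. The closest optimality result known to us is that of Krikorian
\cite{Krikorian}. He shows that there are analytic area-preserving maps for
which the KAM exponent is attained along a sequence of scales. In that
setting the nonlinear terms of the map can be chosen. In \eqref{eq:NLS}
the nonlinearity is prescribed, and it is integrable when the potential
vanishes, so a lower bound must be extracted from the potential alone. We
know of no earlier matching bounds for a PDE.

A lower bound requires a definition of persistence that makes no reference
to a construction. For $U(\theta)=\sum_{k\in\Z^b}U_ke^{-ik\cdot\theta}$ with
$U_k\in H^1_0(0,\pi)$, put
\[
 \norm U_s=\sum_ke^{s|k|}\norm{U_k}_{H^1},\qquad |k|=\sum_a|k_a|.
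\]
Let $s>0$ and let $e_1,\dots,e_b$ be the standard basis of $\Z^b$. We call
$U$ an \emph{$s$-torus with actions $\xi\in\Pi_\nu$} if, for some
$\varpi\in\R^b$, all the functions $U(\theta+\varpi t)$ solve
\eqref{eq:NLS} in $H^{-1}$, and
\begin{equation}\label{eq:torus}
 \norm{U-U^0_\xi}_s\le\sqrt\nu,\qquad
 \int_0^\pi U_{e_a}\phi_{j_a}\dd x=\sqrt{\xi_a}\quad(1\le a\le b).
\end{equation}
The second condition only fixes the label $\xi$ and the origin of the
angles. Let $\Psi(t,\theta)$ be the linearized flow on $H^1_0$ along
$U(\theta+\varpi t)$. The torus is \emph{exponentially unstable} if
\[
 \limsup_{t\to+\infty}t^{-1}\log\sup_\theta\norm{\Psi(t,\theta)}>0.
\]
\emph{Linear stability} has its usual KAM meaning, as in
\cite{DJY,Poschel}: the normal linearized system is reducible to harmonic
oscillators. In that case $\Psi$ grows at most polynomially.

\begin{theorem}[Sharp measure exponent]\label{thm:main}
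Fix $\rho,\kappa\ne0$. On one event of probability one, the following holds
for every finite nonempty $J\subset\N$, every $s,\beta>0$, and all
$0<\nu<\nu_0(B,J,s,\beta)$. Put $b=|J|$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\beta<1/b$, there is a compact set $\Pi_\nu^*\subset\Pi_\nu$ with
\[
 \frac{|\Pi_\nu\setminus\Pi_\nu^*|}{|\Pi_\nu|}\le\exp(-\nu^{-\beta})
\]
such that each $\xi\in\Pi^*_\nu$ carries a linearly stable $s$-torus $U$.
It is a real-analytic embedding, and $\norm{U-U^0_\xi}_s=o(\sqrt\nu)$.
\item If $b\ge2$ and $\beta>1/b$, then $\Pi_\nu$ contains a ball of radius
$\exp(-\nu^{-\beta})$ such that every $s$-torus with actions in this ball
is exponentially unstable.
\item If $b=1$, then \textup{(i)} holds with $\Pi_\nu^*=\Pi_\nu$.
\end{enumerate}
\end{theorem}

\begin{remark}[The exponent]
Let $m_\nu$ be the relative outer measure of the set of actions in
$\Pi_\nu$ that carry no linearly stable $s$-torus. For $b\ge2$ the theorem
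gives, almost surely,
\[
 \lim_{\nu\to0}\frac{\log\log(1/m_\nu)}{\log(1/\nu)}=\frac1b.
\]
Conservation of mass explains this value. The smallest relevant divisors
of order $K$ have size about $K^{1-b}$, and the nonlinearity moves them by
about $K\nu$. The first resonances to cross $\Pi_\nu$ therefore have order
about $\nu^{-1/b}$.
\end{remark}

For the upper bound we prove a joint density estimate for the eigenvalues,
using the products of solutions familiar from inverse spectral theory
\cite{PT}. We combine it with averaging in the manner of Neishtadt
\cite{Neishtadt}, retaining all nearly resonant terms; see \cite{BG,BGRq}
for related normal forms in infinite dimensions.

For the lower bound we locate a resonance
$k\cdot\varpi=\lambda_n+\lambda_m$ of order $K=\nu^{-1/b-o(1)}$. The
instability it causes is measured by a sum over exponentially many trees,
in which cancellation must be excluded. We do not expand this sum. We
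treat $x$ as the evolution variable and the potential on a very short
interval as a control. The commutator construction of Chow \cite{Chow}
then simulates a point nonlinearity of degree $|k|+1$, whose contribution
is a single explicit product. This costs only a factor $K^{-CK}$, which
does not affect the exponent.

Section~2 contains the deterministic spectral facts, and Section~3 the
estimates on Wiener space. Part (i) is proved in Section~4. Section~5
treats the resonant coefficient, and Section~6 proves (ii) and (iii).
Section~7 describes what is left open.

\section{Preliminaries}
Let $\cW=C_0([0,\pi];\R)$ carry the uniform norm and Wiener measure $\PP$.
For $g\in L^2$, write $B\oplus g=B+\rho^{-1}\int_0^xg$; this adds $g$ to
the potential. We put $\cN=\N\setminus J$,
$\lambda_J=(\lambda_{j_a})_{a\le b}$, $[k]=\sum_ak_a$ and
$\langle E\rangle=1+|E|$. The pairing $(f,g)=\int_0^\pi fg\dd x$ is
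bilinear.

\subsection{The operator and its spectrum}
With $\sigma=\rho B$, the operator $A$ is defined by the form
$\int u'\bar v'-\int\sigma(u\bar v)'$ on $H^1_0$. We use the following
facts from \cite[Sections~2 and~3]{DJY}. For every $B\in\cW$ the spectrum
is simple, and $\lambda_n$ and $\phi_n\in H^1_0$ are real analytic in $B$.
Moreover,
\begin{equation}\label{eq:FH}
 \partial_\tau\lambda_n(B\oplus\tau g)|_{\tau=0}=(g,\phi_n^2).
\end{equation}
The form bounds and the min--max principle give
$\norm{\sum q_n\phi_n}_{H^1}^2\asymp\sum n^2|q_n|^2$, uniformly on bounded
sets of paths. Operator estimates on $H^1_0$ refer to the latter norm, and
$h^1$ is the corresponding sequence space. Define the twist matrix by
\[
 (A_J)_{aa}=\kappa(\phi_{j_a}^2,\phi_{j_a}^2),\qquad
 (A_J)_{ac}=2\kappa(\phi_{j_a}^2,\phi_{j_c}^2)\quad(a\ne c).
\]

\begin{proposition}[\cite{DJYspec,DJY}]\label{prop:known}
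There is a set $\cW_*$ of probability one on which
$\lambda_n=n^2+O_{B,\eps}(n^\eps)$ for every $\eps>0$, the eigenvalues are
linearly independent over $\Z$, and all the matrices $A_J$ are invertible.
\end{proposition}

\subsection{Transfer matrices}
In terms of $y^{[1]}=y'-\sigma y$, the equation $(E-A)y=g$ is the case
$\alpha=1$ of the system
\begin{equation}\label{eq:system}
 \binom y{y^{[1]}}'=\alpha(x)\left[
 \begin{pmatrix}\sigma&1\\-E-\sigma^2&-\sigma\end{pmatrix}
 \binom y{y^{[1]}}+\binom0g\right].
\end{equation}
Other functions $\alpha$ will occur in Section~5. Let $y(x;E)$ and
$\tilde y(x;E)$ be the homogeneous solutions with initial data $(0,1)$ and
$(1,0)$. Put $D(E)=y(\pi;E)$ and $\varkappa=|\Im\sqrt E|$.

\begin{lemma}\label{lem:transfer}
Let $\alpha=1$. The following estimates hold with constants depending only
on a bound for $\norm\sigma_\infty$.
\begin{enumerate}[label=\textup{(\alph*)}]
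\item For complex $\sigma$ and $E$, the transfer matrix from $x'$ to $x$,
in the variables $(\langle E\rangle^{1/2}y,y^{[1]})$, has norm at most
$Ce^{\varkappa|x-x'|}$.
\item For real $\sigma$ and $E$,
$|D(E)|\ge c\langle E\rangle^{-C}e^{\pi\varkappa}\min(1,\dist(E,\spec A))$.
In particular $|D'(\lambda_p)|\ge c\langle\lambda_p\rangle^{-C}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a) we may assume $|E|\ge1$. In the variables $(\sqrt Ey,y^{[1]})$, the
coefficient matrix is a bounded perturbation of a constant normal matrix
with eigenvalues $\pm i\sqrt E$. Gronwall's inequality applies.

For (b), suppose first that $E=-\varkappa^2$ with $\varkappa$ large. Then
$w_\pm=\varkappa y\pm y^{[1]}$ satisfy
$w_\pm'=\pm\varkappa w_\pm+O(|w|)$. The ratio $q=w_-/w_+$ starts at $-1$
and obeys $q'=-2\varkappa q+O(1)$ while $|q|\le1$. Hence $|q|\le1$
throughout, $|q(\pi)|\le1/2$, and $w_+(\pi)\ge ce^{\pi\varkappa}$. This
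gives the claim.

If $E\ge-C$, write $(y,y^{[1]})(\pi)=R(\sin\vartheta,\cos\vartheta)$. By
(a), $R^{\pm1}\le C\langle E\rangle^C$, and $y\ge x/2$ for
$x\le c\langle E\rangle^{-C}$. The identity
$(y^{[1]}\partial_Ey-y\partial_Ey^{[1]})'=y^2$ yields
$\partial_E\vartheta=R^{-2}\int y^2\ge c\langle E\rangle^{-C}$. Since the
eigenvalues are the points where $\vartheta\in\pi\Z$, the claim follows.
\end{proof}

\subsection{Directions that move one eigenvalue}
The next identity is classical for $L^2$ potentials \cite{PT}.

\begin{lemma}\label{lem:dual}
The functions
$Y_j=-2\bigl(y(\cdot;\lambda_j)\tilde y(\cdot;\lambda_j)\bigr)'$ satisfy
$(Y_j,\phi_p^2)=\delta_{jp}$ and $\sup_j\norm{Y_j}_\infty<\infty$. Each
$Y_j$ is an analytic map from $\cW$ to $L^2$.
\end{lemma}

\begin{proof}
Let $\phi=\phi_p$ and $W(f,g)=fg'-f'g$. Integration by parts gives
\[
 2\int\phi^2(y\tilde y)'
 =\int\phi y\,W(\phi,\tilde y)+\phi\tilde y\,W(\phi,y).
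\]
If $p=j$, the integrand is $-\phi^2$. If $p\ne j$, it is the derivative of
$W(\phi,y)W(\phi,\tilde y)/(\lambda_p-\lambda_j)$, and $W(\phi,y)$ vanishes
at both endpoints. Lemma~\ref{lem:transfer}(a) gives
$j|y|+|y'|+|\tilde y|+j^{-1}|\tilde y'|\le C$, whence the uniform bound.
Finally, solutions of \eqref{eq:system} depend analytically on
$(\sigma,E)\in C^0\times\C$ as elements of $C^1$.
\end{proof}

\section{Quantitative nondegeneracy on Wiener space}
Since $\cW$ is separable, it suffices to prove an almost-sure statement on
some ball around each $B_0\in\cW_*$. Constants may depend on this ball and
on $J$.

\subsection{The law of the eigenvalues}
\begin{proposition}[Joint densities]\label{prop:density}
Each $B_0\in\cW_*$ is the center of a ball $\cU$ on which
$|\lambda_j-\lambda_p|\ge c|j^2-p^2|$, and such that, for every
$S\subset\N$ with $|S|\le b+3$, the law of $(\lambda_j)_{j\in S}$ under
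$\PP|_\cU$ has density at most $C$. The constant is independent of $S$.
\end{proposition}

\begin{proof}
A variation $\dot\sigma$ of the primitive produces
\begin{equation}\label{eq:variation}
 \dot\lambda_j=-(\dot\sigma,(\phi_j^2)'),\qquad
 (\dot\phi_j,\phi_p)=-\frac{(\dot\sigma,(\phi_j\phi_p)')}
 {\lambda_j-\lambda_p}\quad(p\ne j).
\end{equation}
Thus $|\dot\lambda_j|\le Cj\norm{\dot\sigma}_\infty$. The bound
$\lambda_{j+1}-\lambda_j\ge cj$ holds at $B_0$ and therefore persists on a
small ball. There
$|(\dot\phi_j,\phi_p)|\le C\norm{\dot\sigma}_\infty/|j-p|$, so
$B\mapsto\phi_j\in L^2$ is Lipschitz uniformly in $j$. After shrinking the
ball, the matrix $\bigl((Y_i(B_0),\phi_j(B)^2)\bigr)_{i,j\in S}$ is within
$1/2$ of the identity for all $S$ and all $B\in\cU$.

Condition on the part of the noise orthogonal to the $Y_i(B_0)$, $i\in S$.
The remaining part is $\sum t_iY_i(B_0)$, where $t$ is Gaussian. Its
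density is bounded uniformly in $S$, because the $Y_i(B_0)$ are linearly
independent and uniformly bounded. The set $\{t:B\in\cU\}$ is convex. By
\eqref{eq:FH}, the map $t\mapsto(\lambda_j)_{j\in S}$ is injective on it
and has a $2$-Lipschitz inverse. The density bound follows.
\end{proof}

\begin{proposition}[Null sections]\label{prop:sections}
Let $\mathcal A\subset\R^\N$ be a Borel set whose sections in the variables
$\lambda_J$ are all Lebesgue null. Then
$\PP\{(\lambda_n)_n\in\mathcal A\}=0$.
\end{proposition}

\begin{proof}
Let $\chi\ge0$ be a Lipschitz cutoff on $\cW$, equal to one near $B_0$. If
its support is small, the maps $\chi Y_j:\cW\to L^2$, $j\in J$, are bounded
and Lipschitz. Such maps belong to the Malliavin space
$\mathbb D^{1,2}(L^2)$, since a bounded operator from $\cW$ to $L^2$ is
Hilbert--Schmidt on the Cameron--Martin space. They therefore have a
square-integrable divergence \cite{Bogachev,Nualart}.

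Let $\mathsf m$ be the law of $(\lambda_n)_n$ under $\chi\dd\PP$, and let
$g\in C^1_b$ depend on finitely many coordinates. By \eqref{eq:FH} and
Lemma~\ref{lem:dual}, the derivative of $g(\lambda)$ along $Y_j$ is
$\partial_jg(\lambda)$. Gaussian integration by parts gives
$|\int\partial_jg\dd\mathsf m|\le C\norm g_\infty$ for $j\in J$. Hence
translation by $t\in\R^J$ changes $\mathsf m$ by at most $C|t|$ in total
variation. By Fubini's theorem, $\mathsf m(\mathcal A+t)=0$ for almost
every $t$. Letting $t\to0$ gives $\mathsf m(\mathcal A)=0$.
\end{proof}

\subsection{Small divisors}
Assume $b\ge2$ until the proof of (iii). For a rational
$0<\eps<1/(100b)$ and a large power of two $K$, set
\begin{equation}\label{eq:scales}
 L=K^{1+\eps},\qquad \delta=K^{9/8-b},\qquad \nu_K=K^{\eps-b}.
\end{equation}
For $N\ge2$ and $0<t\le1$, let
$\mathcal V_N=\{k\cdot\lambda_J:|k|\le N,\ |[k]|\le2\}$. For distinct
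$p,p'\in\cN$, write $p\sim p'$ if $\lambda_p+\lambda_{p'}$ or
$\lambda_p-\lambda_{p'}$ is within $t$ of $\mathcal V_N$. Define three
events:
\begin{itemize}
\item $\mathcal B_1(N,t)$: $|k\cdot\lambda_J|\le t$ for some $k\ne0$ as
above, or $\lambda_p$ or $2\lambda_p$ is within $t$ of $\mathcal V_N$ for
some $p\in\cN$;
\item $\mathcal B_2(N,t)$: $p\sim p'$ for some $p,p'$;
\item $\mathcal B_3(N,t)$: $p\sim p'$ and $p\sim p''$ for some distinct
$p,p',p''$.
\end{itemize}
A path is \emph{$K$-separated} if neither $\mathcal B_1(3L,2\delta)$ nor
$\mathcal B_3(3L,2\delta)$ occurs.

\begin{proposition}\label{prop:divisors}
Almost surely the following statements hold for every $\eps$ as above.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For large $N$, $|k\cdot\lambda_J+l\cdot\lambda|>N^{1-b-\eps}$
whenever $(k,l)\in\Z^b\times\Z^{\cN}$ is nonzero, $|k|\le N$, $|[k]|\le2$
and $|l|\le2$.
\item The path is $K$-separated for all large $K$.
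\item $|k\cdot\lambda_J-\lambda_p|\ge c\langle k\rangle^{-b-1}$ for all
$(k,p)\in\Z^b\times\N$ other than the pairs $(e_a,j_a)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Restrict $\PP$ to the part of $\cU$ on which $|\lambda_p-p^2|\le Mp^{\eps/4}$
for all $p$, with $M$ arbitrary. If $[k],k_3,\dots,k_b$ are fixed, the
numbers $k\cdot\lambda_J$ form a progression of step
$\lambda_{j_2}-\lambda_{j_1}\ge c$. So the $t$-neighborhood of
$\mathcal V_N$ meets each unit interval in measure at most $Cx$, where
$x=N^{b-2}t$.

In $\mathcal B_1$ only indices $p\le C\sqrt N$ matter, and the purely
tangential divisors contribute at most $\sum_kCt/|k|\le Cx\log N$. The
relation $p\sim p'$ forces $|p^2-p'^2|\le CN$. Thus $p\le CN$, and there
are at most $C\min(\sqrt N,N/p)$ choices of $p'$. This leaves
$O(N\log N)$ pairs and $O(N^{3/2})$ triples. Each eigenvalue involved lies
in a fixed interval of length $CN^{\eps/4}$. Integrating the density bound
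of Proposition~\ref{prop:density}, with $\lambda_J$ last, gives
\[
 \PP(\mathcal B_1)\le CN^{1/2+\eps}x,\qquad
 \PP(\mathcal B_2)\le CN^{1+3\eps/4}x,\qquad
 \PP(\mathcal B_3)\le CN^{3/2+\eps}x^2.
\]
For $t=(N/2)^{1-b-\eps}$, the first two bounds are summable over dyadic
$N$. For $(N,t)=(3L,2\delta)$, the first and third are $O(K^{-1/8})$. The
Borel--Cantelli lemma gives (a) and (b).

For fixed $k$, the inequality in (c) with $c=1$ fails for some $p$ with
probability at most $C\langle k\rangle^{1/2+\eps-b-1}$. This is summable
over $\Z^b$. The finitely many exceptions are nonzero by
Proposition~\ref{prop:known}.
\end{proof}

We record what separation means for the linearized equation. A \emph{site}
is a triple $(k',p,\varsigma)\in\Z^b\times\N\times\{\pm1\}$. Its
\emph{level} is $\varsigma\lambda_p-k'\cdot\lambda_J$ and its \emph{sector}
is $[k']-\varsigma$. Two sites of one sector are \emph{linked} if their
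Fourier indices differ by at most $L$ and their levels by at most $\delta$.

\begin{lemma}\label{lem:links}
Let $B\in\cU$ be $K$-separated.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $[k']=1$, $|k'|\le L$, and $(k',p)$ is not one of the pairs
$(e_a,j_a)$, then $|k'\cdot\lambda_J-\lambda_p|>\delta$.
\item Each component of the link graph is a single site, a pair of sites
with distinct indices $p,p'\in\cN$ at most $CL$, or a translate in $k'$ of
the cluster $\{(\varsigma e_a,j_a,\varsigma)\}_{a,\varsigma}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The absence of $\mathcal B_1$ gives (a). A site $(k',j_a,\varsigma)$ has
level $-(k'-\varsigma e_a)\cdot\lambda_J$. For the same reason, it is
linked only to the sites of its own cluster. Also, distinct sites with the
same $p\in\cN$ cannot be joined by one or two links. A site with $p\in\cN$
and two neighbors would therefore produce $\mathcal B_3$.
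\end{proof}

\subsection{Resonances at every scale}
A \emph{label of size $K$} is a triple $(k,n,m)\in\Z^b\times\cN^2$ with
\[
 [k]=2,\qquad 1\le k_a\le\frac K{\log K}\quad(3\le a\le b),\qquad
 \sqrt{K/2}\le n<m\le\Bigl(1+\frac1{\log K}\Bigr)\sqrt{K/2}.
\]
Its \emph{detuning} is $f=\lambda_n+\lambda_m-k\cdot\lambda_J$. Put
$\Delta=\lambda_{j_2}-\lambda_{j_1}$.

\begin{proposition}\label{prop:existence}
Almost surely, for every nonempty open interval $I$ and all large $K$, some
label of size $K$ has $f\in K\nu_KI$.
\end{proposition}

\begin{proof}
It is enough to prove the assertion for $f/\Delta$ and one bounded interval
$I$ with rational endpoints. By Proposition~\ref{prop:sections}, we may fix
a sequence $\lambda_n=n^2+O(n^{o(1)})$, $n\in\cN$, and argue for
Lebesgue-almost every $\lambda_J$ with $\Delta>0$.

There are $K^{1-o(1)}$ admissible pairs $(n,m)$. An integer of size $K$ has
at most $K^{o(1)}$ representations as a sum of two squares. Hence the sums
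$\lambda_n+\lambda_m$ contain a $1$-separated set $\Sigma$ of cardinality
$K^{1-o(1)}$. Use the coordinates
\[
 x_1=2\lambda_{j_1}/\Delta,\qquad x_2=1/\Delta,\qquad
 x_a=(\lambda_{j_a}-\lambda_{j_1})/\Delta\quad(a\ge3).
\]
Let $\psi$ be the indicator of $K\nu_KI+\Z$, and set
\[
 \mathsf N(x)=\sum_{S\in\Sigma}\ \sum_{k_3,\dots,k_b}
 \psi\Bigl(Sx_2-x_1-\sum_{a\ge3}k_ax_a\Bigr).
\]
If $\mathsf N(x)>0$, suitable $k_2$ and $k_1$ complete a label of the
required kind. With $M=\lfloor K/\log K\rfloor^{b-2}$, the mean of
$\mathsf N$ over any unit cube is
$\overline{\mathsf N}=K\nu_K|I|M|\Sigma|=K^{\eps-o(1)}$. Parseval's
identity in $x_1,x_3,\dots,x_b$ shows that the variance equals
\[
 M\sum_{j\ne0}|\widehat\psi(j)|^2
 \int\Bigl|\sum_{S\in\Sigma}e^{2\pi ijSx_2}\Bigr|^2\dd x_2.
\]
Each integral is at most
$\sum_{S,S'}\min(1,|S-S'|^{-1})\le C|\Sigma|\log K$, so the variance is at
most $C\overline{\mathsf N}\log K$. Thus $\mathsf N$ vanishes on a subset
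of the cube of measure at most $K^{-\eps/2}$. This is summable over
dyadic $K$.
\end{proof}

\subsection{Small values of holomorphic Wiener functionals}
The last estimate transfers a lower bound at one smooth path to most
Brownian paths.

\begin{lemma}\label{lem:small}
For every $a>0$ there is $C_a$ such that the following holds for large
integers $d$. Let $G$ be holomorphic on the ball of radius $R\ge d^{C_a}$
in $C_0([0,1];\C)$, with $|G|\le e^d$. Suppose that $|G(w_0)|\ge e^{-d}$
for a real path with $\norm{w_0'}_{L^2}\le1$. Then, with probability at
least $1-d^{-a}$, a standard Brownian motion $\mathsf B$ satisfies
$\norm{\mathsf B}_\infty\le d$ and $|G(\mathsf B)|\ge d^{-C_ad}$.
\end{lemma}

\begin{proof}
Let $P$ be the Taylor polynomial of degree $d$ of $G$ at zero. Cauchy's
estimate gives $|P(w)|\le2e^d(1+\norm w_\infty)^d$ everywhere, and
\begin{equation}\label{eq:Taylor}
 |G(w)-P(w)|\le2e^d(\norm w_\infty/R)^{d}\qquad(\norm w_\infty\le R/2).
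\end{equation}
In particular $|P(w_0)|\ge e^{-d}/2$. Put
$\mathfrak n=(\EE|P(\mathsf B)|^2)^{1/2}$ and
$Q(w)=\EE P(w_0+w+\mathsf B)$. Below, $C$ denotes absolute constants.

We have $|Q(w)|\le d^{Cd}$ if $\norm w_\infty\le1$. By the Cameron--Martin
formula, $|Q(w)|\le e^2\mathfrak n$ if $w$ is real and
$\norm{w'}_{L^2}\le1$. Write $Q(w)=\sum_{j\le d}Q_j(w,\dots,w)$ with
symmetric multilinear forms $Q_j$. Extracting homogeneous parts on a real
ball and polarizing cost a factor $C^d$. The Karhunen--Lo\`eve expansion
$\mathsf B=\sum g_iw_i$ has $\norm{w_i'}_{L^2}=1$ and
$\norm{w_i}_\infty\le1/i$. Therefore
\[
 |Q_j(w_{i_1},\dots,w_{i_j})|
 \le d^{Cd}\min\bigl(\mathfrak n,(i_1\cdots i_j)^{-1}\bigr)
 \le d^{Cd}\mathfrak n^{1/4}(i_1\cdots i_j)^{-3/4}.
\]
The law of complex Brownian motion is rotation invariant, so
$P(w_0)=\EE Q(\sqrt{-1}\,\mathsf B)$. Wick's formula now gives
\[
 |P(w_0)|\le\sum_{2j\le d}(2j-1)!!\sum_{i_1,\dots,i_j}
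 |Q_{2j}(w_{i_1},w_{i_1},\dots,w_{i_j},w_{i_j})|
 \le d^{Cd}\mathfrak n^{1/4},
\]
since $\sum i^{-3/2}<\infty$. Hence $\mathfrak n\ge d^{-Cd}$.

The Carbery--Wright inequality \cite{CW} states that a polynomial of degree
at most $d$ in Gaussian variables satisfies
$\PP\{|P|\le t\norm P_{L^2}\}\le Cd\,t^{1/d}$, independently of the
dimension. It applies here by truncating the expansion of $\mathsf B$ and
taking real or imaginary parts. Choose $t=d^{-(a+2)d}$. On
$\{\norm{\mathsf B}_\infty\le d\}$ the error \eqref{eq:Taylor} is at most
$t\mathfrak n/2$ if $C_a$ is large, and the complementary event has
probability $O(e^{-d^2/2})$.
\end{proof}

\section{Partial normal form and KAM construction}
Fix a path in $\cW_*$ satisfying Proposition~\ref{prop:divisors}(a). Given
$\beta<1/b$, choose $\beta'>\beta$ and $\eps$ with $\beta'(b+\eps)<1$. Put
\[
 N=\lceil\nu^{-\beta'}\rceil,\qquad \delta_N=N^{1-b-\eps},\qquad
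 \vartheta=N\nu/\delta_N\longrightarrow0,\qquad \varrho=C_*\sqrt\nu,
\]
where $C_*$ is a large constant depending on $s$ and $J$.

\subsection{Averaging with an exponentially small remainder}
In the coordinates $u=\sum q_n\phi_n$, the Hamiltonian on
$h^1\times h^1\ni(q,\bar q)$ is $H_2+P_4$, with
$H_2=\sum\lambda_nq_n\bar q_n$ and $P_4=\frac\kappa2\int u^2\bar u^2$. We
use $X_G=(-i\partial_{\bar q}G,i\partial_qG)$ and write $|G|_\varrho$ for
the supremum of $\norm{X_G}$ on the complex ball of radius $\varrho$. Since
$H^1_0$ is an algebra, $|P_4|_{2\varrho}\le C\nu^{3/2}$. The \emph{divisor}
of a monomial $q^{\mathbf a}\bar q^{\mathbf b}$ is
$(\mathbf a-\mathbf b)\cdot\lambda$.

Fix a real even $\chi\in C_c^\infty(-1,1)$ equal to one near zero. Both
$\chi(x)$ and $(1-\chi(x))/x$ belong to $H^1(\R)$, so they are Fourier
transforms of integrable functions. Let $\Xi$ and $\Gamma$ multiply a
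monomial with divisor $x$ by $\chi(x/\delta_N)$ and
$i(1-\chi(x/\delta_N))/x$, respectively. These operators are weighted time
integrals of the composition with the flow of $H_2$, which is isometric.
Hence
\[
 |\Xi G|_\varrho\le C|G|_\varrho,\qquad
 |\Gamma G|_\varrho\le C\delta_N^{-1}|G|_\varrho,\qquad
 \mathrm dH_2[X_{\Gamma G}]=\Xi G-G.
\]
The last identity holds on finitely supported sequences and extends by
continuity. Both operators preserve reality and phase invariance.

\begin{proposition}\label{prop:NF}
For small $\nu$ there is a real-analytic symplectic map $\Phi$ on the ball
of radius $\varrho$, with $\norm{\Phi-\Id}\le C\vartheta\sqrt\nu$, such
that $(H_2+P_4)\circ\Phi=H_2+Z+R$ and
\[
 |Z-\Xi P_4|_\varrho\le C\vartheta\nu^{3/2},\qquad
 |R|_\varrho\le C2^{-N}\nu^{3/2}.
\]
The monomials of $Z$ are phase invariant and have divisors in
$(-\delta_N,\delta_N)$.
\end{proposition}

\begin{proof}
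Put $d=\varrho/N$. If $|F|_{\varrho'}\le d/8$, the flow $\Phi_F^t$,
$0\le t\le1$, is defined on the ball of radius $\varrho'-d/2$. The formula
$X_{G\circ\Phi_F^t}=(D\Phi_F^t)^{-1}X_G\circ\Phi_F^t$ and Cauchy's estimate
give
\[
 |G\circ\Phi_F^t-G|_{\varrho'-d}\le Cd^{-1}|F|_{\varrho'}|G|_{\varrho'}.
\]
Start from $Z_0=0$ and $R_0=P_4$ on the ball of radius $2\varrho$. The
time-one map of $F=\Gamma R_j$ transforms $H_2+Z_j+R_j$ into
$H_2+Z_{j+1}+R_{j+1}$, where $Z_{j+1}=Z_j+\Xi R_j$ and, with
$R_j'=R_j-\Xi R_j$,
\[
 R_{j+1}=(Z_j+R_j)\circ\Phi_F^1-(Z_j+R_j)
 -\int_0^1(R_j'\circ\Phi_F^t-R_j')\dd t.
\]
Measure the $j$th terms on the ball of radius $2\varrho-jd$. Inductively,
$|Z_j|+|R_j|\le C\nu^{3/2}$, $|F|\le C2^{-j}\vartheta d$, and
$|R_{j+1}|\le C\vartheta|R_j|\le|R_j|/2$. Stop after $N$ steps.
\end{proof}

\subsection{An abstract KAM theorem}
Enumerate the normal modes by $j\ge1$ and consider
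\[
 \varpi(\xi)\cdot y+\sum_j\Omega_j(\xi)q_j\bar q_j+P,\qquad \xi\in\Pi,
\]
on $\{|\Im\theta|_\infty<s',\ |y|<r^2,\ \norm q+\norm{\bar q}<r\}$, where
$\Pi$ is a closed cube. The norm $\norm\cdot_r$ is the supremum norm with
weights $1,r^{-2},r^{-1}$ on the angle, action and normal components.
Normal frequencies are measured by $\sup_jj^{-1/2}|\Omega_j|$. A star on a
norm means that $\alpha/M$ times the Lipschitz seminorm in $\xi$ is added.
Put $\langle l\rangle_2=\max(1,|\sum j^2l_j|)$. We need the following case
of \cite[Theorem~A]{Poschel}, including its description of the excluded
set.

\begin{theorem}[P\"oschel]\label{thm:KAM}
Assume that $\varpi$, $\varpi^{-1}$ and $\Omega$ have Lipschitz constants
with sum at most $M$, and that $\Omega_j=(j+b)^2+O(j^{1/2})$. For
$(k,l)\ne0$ with $|l|\le2$, assume that $k\cdot\varpi+l\cdot\Omega$
vanishes only on a null set, and nowhere if $k=0$. Let $X_P$ be real
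analytic, with normal components in $h^1$, and Lipschitz in $\xi$. There
are $c,C>0$, depending only on $b,s',M$ and the asymptotic data, such that
the following holds if $0<\alpha\le1$ and
$\eps_P=\norm{X_P}_r^*\le c\alpha$.

There are a closed set $\Pi_\alpha\subset\Pi$ and a Lipschitz family
$\iota_\xi$, $\xi\in\Pi_\alpha$, of embeddings of linearly stable
rotational tori. They are analytic for $|\Im\theta|_\infty<s'/2$, and
$\norm{\iota-\iota^0}_r^*\le C\eps_P/\alpha$, where
$\iota^0(\theta)=(\theta,0,0,0)$. Moreover, there are maps
$\varpi^{(i)},\Omega^{(i)}$ on $\Pi$, $i\ge0$, within $C\eps_P$ of
$\varpi,\Omega$ in the starred norms, such that $\Pi\setminus\Pi_\alpha$ is
covered by the zones
\[
 |k\cdot\varpi^{(i)}+l\cdot\Omega^{(i)}|
 <\frac{\alpha\langle l\rangle_2}{1+|k|^{b+4}},\qquad
 (k,l)\ne0,\quad |l|\le2,\quad |k|>2^{i-1}\text{ if }i\ge1.
\]
\end{theorem}

\subsection{Proof of the upper bound}
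\begin{proof}[Proof of Theorem~\ref{thm:main}(i) for $b\ge2$]
\step{Step 1: the integrable part.}
Split $Z=Z^{\le2}+Z^{\ge3}$ according to the degree in the normal
variables. Write $Z^{\le2}=\overline Z+Z'$, where $\overline Z$ is the
average over the tangential angles. These operations are finite sums of
averages over isometries, so they are bounded for $|\cdot|_\varrho$. By
phase invariance and Proposition~\ref{prop:divisors}(a), every monomial of
$Z'$ has degree greater than $N$, and
\[
 \overline Z=Z_J(I)+\sum_{n\in\cN}Z^{(n)}(I)q_n\bar q_n,\qquad
 I_a=q_{j_a}\bar q_{j_a}.
\]
The Schwarz lemma gives $|Z'+R|_{\varrho/2}\le C2^{-N}\nu^{3/2}$. For
complex $|I_a|<8\nu$, we have $|Z^{(n)}(I)|\le C\nu$ and
$Z_J(I)=\frac12A_JI\cdot I+O(\vartheta\nu^2)$. On $\Pi=[\nu/2,3\nu]^b$ set
\[
 \varpi=\lambda_J+\nabla Z_J(\xi),\qquad \Omega_n=\lambda_n+Z^{(n)}(\xi).
\]
Then $D\varpi=A_J+o(1)$, and the $\Omega_n$ have Lipschitz constants
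bounded uniformly in $n$ and $\nu$.

\step{Step 2: smallness.}
Substitute $q_{j_a}=\sqrt{\xi_a+y_a}\,e^{-i\theta_a}$ and take $s'=2s+2$.
Let $r_0=\sqrt\nu/4$, and allow complex $\xi$ within $\nu/8$ of $\Pi$. If
$C_*$ is large, this domain is mapped into the ball of radius $\varrho/2$.
The perturbation is the sum of $Z'+R$, whose field has
$\norm\cdot_{r_0}$-norm $O(2^{-N}\nu)$, and of terms of degree at least
three, counting $y$ twice, whose field has norm $O(\nu)$. Passing from
$r_0$ to $r$ multiplies the first bound by at most $(r_0/r)^2$ and, by the
Schwarz lemma, the second by $r/r_0$. Choose
\[
 r=2^{-N/3}r_0,\qquad \alpha=2^{-N/10}.
\]
Cauchy's estimate in $\xi$ then gives $\eps_P\le\alpha^3$.

\step{Step 3: the excluded set.}
By Proposition~\ref{prop:known}, $|l\cdot\lambda|\asymp\langle l\rangle_2$
for $1\le|l|\le2$. The indices in $l$ are at most $\langle l\rangle_2$. A
nonempty zone therefore has $\langle l\rangle_2\le C|k|$, and then
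$l\cdot\Omega^{(i)}$ has Lipschitz constant $O(|k|^{1/2})$. In the
direction $A_J^{-1}k$, the function $k\cdot\varpi^{(i)}$ increases at rate
at least $c|k|$. Hence there is $K_1$, independent of $\nu$, such that each
zone with $|k|>K_1$ has measure at most $C\nu^{b-1}\alpha|k|^{-b-4}$. The
finitely many remaining zones are empty for small $\nu$, because
$k\cdot\lambda_J+l\cdot\lambda\ne0$. The same argument for $\varpi,\Omega$
verifies the nonvanishing hypothesis of Theorem~\ref{thm:KAM}. For each $k$
there are $O(|k|^2\log|k|)$ pairs $(l,i)$, so
\[
 |\Pi\setminus\Pi_\alpha|\le C\nu^{b-1}\alpha.
\]

\step{Step 4: return to the equation.}
Compose $\iota_\xi$ with the action--angle map and with $\Phi$. Symplectic
maps of $h^1\times h^1$ preserve the weak form of Hamilton's equations and
linear stability; see \cite[Section~5]{DJY}. We obtain an invariant torus
$U$ of \eqref{eq:NLS} with $U-U^0_\xi=o(\sqrt\nu)$ on the strip of width
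$s+1$, and hence in $\norm\cdot_s$.

The function $(U_{e_a},\phi_{j_a})-\sqrt{\xi_a}$ is $o(\sqrt\nu)$, with
Lipschitz constant $o(\nu^{-1/2})$ on $\Pi_\alpha$. After a translation of
$\theta$ by $o(1)$, condition \eqref{eq:torus} holds with the label
$\xi+g(\xi)$, where $g=o(\nu)$ has Lipschitz constant $o(1)$. Extend $g$ to
$\R^b$ with these bounds. Then $\Id+g$ is a bi-Lipschitz homeomorphism, and
the image of $\Pi$ contains $\Pi_\nu$. The complement of
$\Pi_\nu^*=\Pi_\nu\cap(\Id+g)(\Pi_\alpha)$ has relative measure at most
$C\alpha/\nu\le\exp(-\nu^{-\beta})$.
\end{proof}

\section{The resonant coefficient}
\subsection{Localization and definition}
Return to the scales \eqref{eq:scales} and fix $B_0\in\cW_*$. Since $A_J$
is invertible, we can choose $\eta\in(5/4,7/4)^b$ and a real
$h\in C_c^\infty(0,\pi)$ such that
\[
 (e_2-e_1)\cdot A_J\eta\ne0,\qquad (h,\phi_{j_2}^2-\phi_{j_1}^2)\ne0
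\]
at $B_0$. Let $\cU$ be a ball around $B_0$, of radius less than
$1/(10|\rho|)$, whose double $2\cU$ satisfies
Proposition~\ref{prop:density} and keeps both quantities bounded away from
zero. For a label $(k,n,m)$ of size $K$, put
\[
 \cG=\{B\in\cU:\ B\text{ is $K$-separated and }|f(B)|<K\nu_K\}.
\]
We consider only the $O(K^b)$ labels for which $\cG\ne\emptyset$. They
satisfy $k=k_2(e_2-e_1)+o(K)$ with $k_2\asymp K$. Thus all $k_a$ are
nonzero, $|k|=2r$ for an integer $r\asymp K$, and
\begin{equation}\label{eq:transversal}
 |k\cdot A_J\eta|\asymp K,\qquad
 |\partial_\tau f(B\oplus\tau h)|\asymp K\qquad\text{on }2\cU.
\end{equation}
For $B\in\cG$ there is a unique $\tau_0=O(\nu_K)$ such that $f$ vanishes at
$B^\circ=B\oplus\tau_0h$. The sites $(k,n,+)$ and $(0,m,-)$ are linked at
$B$, so they form a component of its link graph.

Set $j_0=m$ and $k_0=-1$, and introduce the finite-dimensional algebra
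\[
 \mathfrak A=\C[\zeta_0,\dots,\zeta_b]\big/
 \bigl(\zeta_0^{|k_0|+1},\dots,\zeta_b^{|k_b|+1}\bigr).
\]
Give $\zeta_a$ the charge $\sgn k_a$, additive under products, and let
$\mathfrak A_\pm$ be the span of the monomials of charge $\pm1$. Given
$E_0,\dots,E_b$, let $\mathcal E$ be the derivation with
$\mathcal E\zeta_a=(\sgn k_a)E_a\zeta_a$. A monomial in $\mathfrak A_\pm$
is an eigenvector of $\pm\mathcal E$; call the eigenvalue its
\emph{energy}. The top monomial $\ft=\prod_{a\ge0}\zeta_a^{|k_a|}$ has
degree $2r+1$, charge one, and energy $E_\ft=\sum_{a\ge0}k_aE_a$. Monomials
in $\mathfrak A_\pm$ other than $\ft$ and the $\zeta_a$ are called
\emph{intermediate}. Consider the triangular system
\begin{equation}\label{eq:nil}
 (\mathcal E-A)u=u^2v,\qquad(-\mathcal E-A)v=uv^2,\qquad
 u(x)\in\mathfrak A_+,\quad v(x)\in\mathfrak A_-.
\end{equation}

At $B^\circ$ take $E_a=\lambda_{j_a}$, so that $E_\ft=\lambda_n$. All
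intermediate energies are $O(K)$ and lie at distance at least $\delta/2$
from the spectrum. This follows from Lemma~\ref{lem:links}(a) for monomials
without $\zeta_0$ and from Lemma~\ref{lem:links}(b) for the others, since
$K\nu_K=o(\delta)$. We solve \eqref{eq:nil} as follows. The coefficient of
$\zeta_a$ is $y(\cdot;E_a)$, the intermediate coefficients satisfy
Dirichlet conditions, and $u_\ft$ has zero Cauchy data at $x=0$. The
\emph{resonant coefficient} is
\begin{equation}\label{eq:c}
 \fc(B^\circ)=-y^{[1]}(\pi;E_\ft)\,u_\ft(\pi)
 =\bigl(y(\cdot;\lambda_n),(u^2v)_\ft\bigr).
\end{equation}
The second equality is Green's formula.

\subsection{A lower bound}
\begin{proposition}\label{prop:coefficient}
For large $K$, uniformly in the label,
\[
 \PP\{B\in\cG:|\fc(B^\circ)|<\exp(-K\log^4K)\}\le K^{-b-1}.
\]
\end{proposition}

\begin{proof}
\step{Step 1: a holomorphic extension.}
Let $\ell=K^{-\Lambda}$, with a large constant $\Lambda$. In this step the
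exponents $C$ do not depend on $\Lambda$. The noise has three independent
parts: its restriction to $(0,\ell)$, its component along $h$, and the
rest. Condition on the rest. We may assume that the resulting fiber
contains a path $B_1\in\cG$. Put $\sigma_1=\rho B_1^\circ$.

A \emph{local datum} is a pair
$(\alpha,\tilde\sigma)\in L^\infty(0,\ell;\C)^2$ with
$\norm\alpha_\infty<4$ and $\norm{\tilde\sigma}_\infty<1$. Given such a
pair and a complex number $|\tau|\le1$, use \eqref{eq:system} with
\[
 \sigma=\sigma_1(\ell)+\tilde\sigma\ \text{ on }(0,\ell),\qquad
 \alpha=1,\quad\sigma=\sigma_1+\tau\int_0^xh\ \text{ on }(\ell,\pi).
\]
The datum of $B_1$ together with $\tau=0$ gives back $B_1^\circ$. For
$|E|\le CK$, transfer matrices within $(0,\ell)$ are $\Id+O(K\ell)$. By
Lemma~\ref{lem:transfer}(a), $|D|\le K^Ce^{\pi\varkappa}$, and a change of
datum changes $D$ by at most $K^C\ell e^{\pi\varkappa}$.

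Consider the $b+2$ equations
\begin{equation}\label{eq:shell}
 D(E_0)=\dots=D(E_b)=D(E_\ft)=0
\end{equation}
for $(E_0,\dots,E_b,\tau)$. At $B_1^\circ$ their Jacobian has an inverse of
norm at most $K^C$, by Lemma~\ref{lem:transfer}(b) and
\eqref{eq:transversal}. Cauchy's estimate bounds the second derivatives by
$K^C$. If $\Lambda$ is large, the contraction principle gives, for every
datum, a unique solution in a ball of radius $K^{-C}$ around the original
one. It moves by at most $K^C\ell$ and is holomorphic in the datum.

Consequently the bound $|D|\ge K^{-C}e^{\pi\varkappa}$ at the intermediate
energies, given by Lemma~\ref{lem:transfer}(b) at $B_1^\circ$, holds for
every datum. The Dirichlet Green function is the product of the solutions
issuing from the two endpoints, divided by $D$. It is therefore bounded by
$K^C$. We can now solve \eqref{eq:nil} as before, and the first expression
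in \eqref{eq:c} defines a holomorphic function $\fc(\alpha,\tilde\sigma)$.
Let $M_j$ be the sum of the supremum norms of the coefficients of $u$ and
$v$ of degree $2j+1$. Then
\[
 M_0\le K^C,\qquad M_j\le K^C\sum_{i_1+i_2+i_3=j-1}M_{i_1}M_{i_2}M_{i_3}.
\]
There are at most $7^j$ ternary trees with $j$ internal vertices, so
\begin{equation}\label{eq:c-upper}
 |\fc(\alpha,\tilde\sigma)|\le K^{CK}.
\end{equation}

For every $B\in\cG$ in the fiber,
\begin{equation}\label{eq:agree}
 \fc(B^\circ)=\fc\bigl(1,\rho(B-B(\ell))\bigr).
\end{equation}
Indeed, an additive constant in $\sigma$ is immaterial, so $B^\circ$
corresponds to this datum and a real $\tau$. Along the segment from
$B_1^\circ$ to $B^\circ$, the change on $(0,\ell)$ contributes
$O(K^C\ell^{1/2})$ to the derivatives of $\lambda_J,\lambda_n,\lambda_m$,
by \eqref{eq:variation}. Since $f$ vanishes at both ends,
\eqref{eq:transversal} gives $\tau=O(K^C\ell^{1/2})$. The uniqueness
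statement for \eqref{eq:shell} applies.

\step{Step 2: commutators.}
Write $\mathsf z=(u,v)$ and $\mathsf p=(u',v')$. On
$(\mathfrak A_+\times\mathfrak A_-)^2$ consider the polynomial vector fields
\[
 X_0=\mathsf p\,\partial_{\mathsf z},\qquad
 X_1=(-\mathcal Eu,\mathcal Ev)\,\partial_{\mathsf p},\qquad
 Q_j=(uv)^j\mathsf z\,\partial_{\mathsf p}.
\]
Where the potential is zero, \eqref{eq:nil} is the flow in $x$ of
$X=X_0+X_1+Q_1$. Where it is one, the field is $X+Q_0$. Both flows are
entire, because the system is triangular. The fields $X_1,Q_0,Q_1,\dots$
commute, and
$[Q_0,X]=\mathsf z\,\partial_{\mathsf z}-\mathsf p\,\partial_{\mathsf p}$.
The operator $\ad=[[Q_0,X],\,\cdot\,]$ multiplies $X_0,X_1,Q_j$ by
$-2,2,2j+2$, respectively. In particular
$[[\ad^2Q_0,X],X]=4\ad X$, and
\begin{equation}\label{eq:Q1}
 48Q_1=\ad^3X-[[\ad^2Q_0,X],X].
\end{equation}
Both terms are brackets of length seven in $X$ and $Q_0$. For functions
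$F,G$ of $\mathsf z$ one computes
$[F\partial_{\mathsf p},[G\partial_{\mathsf p},X]]
=-(DF\,G+DG\,F)\partial_{\mathsf p}$. Hence
\begin{equation}\label{eq:Qij}
 [Q_i,[Q_j,X]]=-2(i+j+1)Q_{i+j}.
\end{equation}

A \emph{word} is a composition of flows of $X$ and $X+Q_0$, each for time
$t$ or $-t$. It \emph{represents} a field $Y$ at order $N$ if it equals
$\Id+t^NY+O(t^{N+1})$, locally uniformly in the state and the energies. The
fields $X$ and $Q_0$ are represented at order one. Inverses represent
negatives, and products represent sums at the same order. Group commutators
represent brackets, the orders being added. Start from \eqref{eq:Q1} and
apply \eqref{eq:Qij} recursively, splitting each index into nearly equal
halves. Each halving multiplies the length by at most six, up to an
additive constant. We obtain a word of length $l\le Cr^3$ that represents
$c_rQ_r$ at order $N=8r-1$, where $c_r$ is a nonzero integer. This word is
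a commutator, so its times sum to zero.

\step{Step 3: one potential with a large coefficient.}
Replace the times $t$ and $-t$ in this word by independent complex numbers
$t_1$ and $t_2$ of modulus less than $\varrho=\ell/(4l)$. We encode the
result by a local datum. Take $\alpha=1$ on $(0,\ell/2)$. Divide
$(\ell/2,3\ell/4)$ into $l$ equal intervals, one for each letter, and put
$\alpha=t_i/\varrho$ on an interval whose letter has time $t_i$. On
$(3\ell/4,\ell)$ let $\alpha$ be the constant for which
$\int_0^\ell\alpha=\ell$. Finally, let $\tilde\sigma(\ell)=0$, with
$\tilde\sigma'=\alpha$ on the letters $X+Q_0$ and $\tilde\sigma'=0$
elsewhere. In the variables $(y,y^{[1]}+\sigma y)$, system
\eqref{eq:system} reproduces the prescribed flows. Denote the corresponding
value of $\fc$ by $g(t_1,t_2)$. If $t_1,t_2>0$, the substitution
$x\mapsto\int_0^x\alpha$ shows that
\begin{equation}\label{eq:physical}
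 g(t_1,t_2)=\fc(1,\tilde\sigma_0)
 \quad\text{for a real $\tilde\sigma_0$ with }
 \tilde\sigma_0(\ell)=0,\ \ 0\le\tilde\sigma_0'\le1.
\end{equation}

Now let $(t_1,t_2)=(t,-t)$. Modulo $t^{N+1}$, the datum describes zero
potential on $(0,\ell)$ with the map $\Id+t^Nc_rQ_r$ inserted at $\ell/2$.
For degree reasons, $Q_r$ changes only the component $u'_\ft$. Thus the
solution of \eqref{eq:shell} and, successively, the initial slopes of all
intermediate coefficients are independent of $t$ modulo $t^{N+1}$. By
Green's formula, the jump of $u'_\ft$ gives
\[
 g(t,-t)=g(0,0)+t^Nc_r\,y(\ell/2;E_\ft)\,
 \bigl((uv)^ru\bigr)_\ft(\ell/2)+O(t^{N+1}).
\]
Only the linear terms of $u$ and $v$ contribute to $((uv)^ru)_\ft$, which
is therefore a positive integer times
$\prod_{a\ge0}y(\ell/2;E_a)^{|k_a|}$. For these energies,
$|y(\ell/2;E)|=|\sin(\sqrt E\ell/2)/\sqrt E|\ge\ell/4$. The coefficient of
$t^N$ thus has modulus at least $(\ell/4)^{2r+2}$.

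Let $P$ be the Taylor polynomial of $g$ of degree $K^2$. By
\eqref{eq:c-upper}, $|g-P|\le K^{CK}2^{-K^2}$ on the square
$[0,\varrho/2]^2$. By Markov's inequality, each partial derivative of $P$
increases the supremum on this square by a factor of at most
$4K^4/\varrho$. Applying $(\partial_{t_1}-\partial_{t_2})^N$ at the origin,
we obtain
\[
 (\ell/4)^{2r+2}\le(8K^4/\varrho)^N\sup_{[0,\varrho/2]^2}|P|.
\]
Since $N=O(K)$, some datum as in \eqref{eq:physical} satisfies
\begin{equation}\label{eq:c-lower}
 |\fc(1,\tilde\sigma_0)|\ge K^{-C_\Lambda K}.
\end{equation}

\step{Step 4: typical potentials.}
Put $G(w)=\fc\bigl(1,\rho\sqrt\ell\,w(1-\cdot/\ell)\bigr)$. This function
is holomorphic for $\norm w_\infty<1/(|\rho|\sqrt\ell)$. The datum in
\eqref{eq:agree} corresponds to a standard Brownian motion $w$, independent
of the conditioning. The datum $\tilde\sigma_0$ corresponds to a path with
$\norm{w_0'}_{L^2}\le1$. Take $d=\lceil K\log^2K\rceil$, $a=b+1$ and
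$\Lambda\ge5C_a$. By \eqref{eq:c-upper} and \eqref{eq:c-lower},
Lemma~\ref{lem:small} applies for large $K$, uniformly in the fiber. Since
$d^{-C_ad}\ge\exp(-K\log^4K)$, the proposition follows.
\end{proof}

\section{Instability and proof of the main theorem}
\subsection{The linearized operator}
The space $\mathcal H=L^2(\T^b;H^1_0\times H^1_0)$ has an orthogonal basis
indexed by the sites: $(k',p,\varsigma)$ corresponds to
$e^{-ik'\cdot\theta}\phi_p$ in the component $\varsigma$. For frequencies
$\varpi$, let $\cD_\varpi$ be diagonal with entries
$\varsigma\lambda_p-k'\cdot\varpi$. Put
\[
 P(u,v)=\kappa\begin{pmatrix}2uv&u^2\\-v^2&-2uv\end{pmatrix}.
\]
For an invariant torus, the operator $\cF=\cD_\varpi+P(U,\overline U)$
generates the complexified linearized flow, in the sense that
$(e^{-it\cF}w)(\theta+\varpi t)=\Psi(t,\theta)w(\theta)$. If the torus is
not exponentially unstable, the Laplace transform shows that
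$(\cF-\mu)^{-1}$ is holomorphic and bounded on every half-plane
$\Im\mu\ge y>0$.

Let $\mathfrak B$ be the algebra of multiplications by
$Y(\theta)=\sum Y_{k'}e^{-ik'\cdot\theta}$, with operator-valued
coefficients, that preserve the sectors and have real matrix entries. Its
norm is $\sum e^{s|k'|}\norm{Y_{k'}}$. The next lemma is an instance of
Friedrichs' method of similar operators \cite{Friedrichs}.

\begin{lemma}\label{lem:similar}
Let $b\ge1$, $\varpi\in\R^b$ and $d>0$. If $\norm P_{\mathfrak B}\le cd$,
then $\cD_\varpi+P=(1+X)(\cD_\varpi+Z)(1+X)^{-1}$, where
$\norm X_{\mathfrak B}\le1/2$ and
$\norm Z_{\mathfrak B}\le C\norm P_{\mathfrak B}$. The operator $Z$
connects only sites whose diagonal entries differ by less than $d$.
\end{lemma}

\begin{proof}
Let $x$ be the difference of the diagonal entries at the row and the column
of a matrix entry. Let $\Xi$ and $\Gamma$ multiply this entry by
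$\chi(x/d)$ and $(\chi(x/d)-1)/x$. As in Section~4, these are weighted time
integrals of the isometries $Y\mapsto e^{it\cD_\varpi}Ye^{-it\cD_\varpi}$.
So $\norm\Xi\le C$, $\norm\Gamma\le C/d$, and
$[\cD_\varpi,\Gamma Y]=\Xi Y-Y$. Solve
\[
 Y=P+P\,\Gamma Y-(\Gamma Y)(\Xi Y)
\]
by contraction, and take $X=\Gamma Y$, $Z=\Xi Y$. Then
$(\cD_\varpi+P)(1+X)=(1+X)(\cD_\varpi+Z)$. Since $[\cD_\varpi,X]$ is
bounded, $1+X$ and its inverse preserve the domain of $\cD_\varpi$.
\end{proof}

\subsection{Reduction to the resonant pair}
Fix $B\in\cG$ and put $R=K^{\eps}\nu_K$, so that $LR=o(\delta)$. Let $z$
and $\tau$ be complex numbers of modulus less than $R$, and replace $A$ by
$A+\tau h$. The spectral gaps are bounded below and $h$ is a bounded
multiplier on $H^1_0$. Hence the eigenpairs extend holomorphically, with
$(\phi_p(\tau),\phi_p(\tau))=1$ and $\lambda_p(\tau)=\lambda_p+O(\tau)$
uniformly in $p$.

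\paragraph{The truncated torus.}
We seek $U$, with Fourier support in $\{[k']=1,\ |k'|\le L\}$, and $\varpi$
such that, for these $k'$,
\begin{equation}\label{eq:Galerkin}
 (k'\cdot\varpi-A-\tau h)U_{k'}=\kappa z(U^2U^*)_{k'},\qquad
 (U_{e_a},\phi_{j_a}(\tau))=\sqrt{\eta_a},
\end{equation}
where $U^*(\theta)=U(-\theta)$. The components $(e_a,j_a)$ express $\varpi$
as a function of $U$, with $\varpi=\lambda_J(\tau)+O(z)$. On the other
components the left side has an inverse of norm $O(1/\delta)$, by
Lemma~\ref{lem:links}(a). This gives a fixed-point equation for $U$. On any
fixed ball of $\norm\cdot_s$ or $\norm\cdot_0$, its Lipschitz constant is
$O(R/\delta+LR^2/\delta^2)=o(1)$. The solution is holomorphic in $(z,\tau)$
and satisfies
\begin{equation}\label{eq:frequency}
 \norm U_s\le C,\qquad
 \varpi=\lambda_J(\tau)+zA_J(\tau)\eta+O(|z|^2/\delta).
\end{equation}
For real parameters its coefficients are real, so $U^*=\overline U$. For
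$z>0$, the function $\sqrt zU$ is an approximate torus with actions $z\eta$.

\paragraph{The Schur complement.}
Let $\cF_L$ be the compression of $\cD_\varpi+zP(U,U^*)$ to the sites of
sector one with $|k'|\le L$. Let $|\mu+\lambda_m|<\delta/4$. By
Lemma~\ref{lem:links}(b), after removal of the sites $(k,n,+)$ and
$(0,m,-)$ the operator $\cF_L-\mu$ has an inverse of norm $O(1/\delta)$.
This inverse is given by a Neumann series, which also converges with the
weight $e^{s|k'|}$. The operator $\operatorname{diag}(1,-1)(\cF_L-\mu)$ has
a symmetric matrix. Its Schur complement on the two sites is
\[
 S=\begin{pmatrix}
 \lambda_n(\tau)-k\cdot\varpi-\mu+g_{11}&g_{12}\\
 g_{12}&\lambda_m(\tau)+\mu+g_{22}\end{pmatrix}.
\]
The $g_{ij}$ are holomorphic in $(\mu,z,\tau)$ and real for real arguments.
Since $n\asymp m$, they are $O(z)$.

The equation $S_{22}=0$ determines $\mu=-\lambda_m(\tau)+O(z)$. By
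\eqref{eq:frequency}, substitution gives
$S_{11}=f(\tau)-z(k\cdot A_J\eta+O(1))$. For $|\tau|<K^{\eps/2}\nu_K$,
Rouch\'e's theorem and \eqref{eq:transversal} provide a unique holomorphic
solution $(\mu_*(\tau),z_*(\tau))$ of $S_{11}=S_{22}=0$, and
\begin{equation}\label{eq:center}
 z_*(\tau)=\frac{f(\tau)}{k\cdot A_J\eta}\bigl(1+O(K^{-1})\bigr).
\end{equation}

\begin{lemma}\label{lem:F}
The function $g_{12}$ is divisible by $z^r$. The value $F(\tau)$ of
$z^{-r}g_{12}$ at $(\mu_*(\tau),z_*(\tau),\tau)$ satisfies $|F|\le K^{CK}$
and $|F(\tau_0)|\ge K^{-CK}|\fc(B^\circ)|$.
\end{lemma}

\begin{proof}
Let $w=(w^+,w^-)$ have component one at $(0,m,-)$ and zero at $(k,n,+)$,
and solve $(\cF_L-\mu)w=0$ at all other sites. Then
\[
 g_{12}=\kappa z\bigl(\phi_n(\tau),(2UU^*w^++U^2w^-)_k\bigr).
\]
By induction, the coefficients of $z^j$ in $U$ and $w$ are supported in
$|k'|\le2j+1$ and $|k'|\le2j$, respectively. This proves divisibility, and
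the Schwarz lemma gives $|F|\le CR^{-r}\le K^{CK}$.

At $\tau_0$ we have $z_*=0$ and $\mu_*=-\lambda_m(\tau_0)$, so $F(\tau_0)$
is the coefficient of $z^r$ in $g_{12}$. Only terms with equality in the
support bounds contribute, and their Fourier indices must add up to $k$
without cancellation. The corrections to $\varpi$ do not enter the
equations for these terms, since the coefficients of lower order vanish at
the same Fourier index. Their recursion is therefore \eqref{eq:nil}, with
\[
 u=U+\zeta_0w^+,\qquad v=U^*+\zeta_0w^-,\qquad
 \zeta_a=e^{-i(\sgn k_a)\theta_a}\quad(a\ge1),
\]
apart from a factor $\kappa z$ at each of the $r$ cubic vertices and the
normalization of the linear terms. Writing
$N_p=\norm{y(\cdot;\lambda_p)}_{L^2}$ at $B^\circ$, we obtain
\[
 F(\tau_0)=\frac{\kappa^r\,\fc(B^\circ)}{N_nN_m}
 \prod_{a=1}^b\Bigl(\frac{\sqrt{\eta_a}}{N_{j_a}}\Bigr)^{|k_a|}.
\]
Lemma~\ref{lem:transfer}(a) gives $N_p\le C$.
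\end{proof}

Write $F_B=F(0)$ and $\varpi^\sharp=\lambda_J+fA_J\eta/(k\cdot A_J\eta)$.
Both are Borel functions on $\cG$ and do not depend on $s$.

\begin{proposition}\label{prop:good}
For almost every $B\in\cU$, all large $K$, and every label of size $K$ with
$B\in\cG$, one has $|F_B|\ge\exp(-K\log^6K)$ and
\begin{equation}\label{eq:offsector}
 \dist(k'\cdot\varpi^\sharp,\spec A)\ge K^{1/8-b}
 \qquad([k']\ne1,\ |k'|\le L).
\end{equation}
\end{proposition}

\begin{proof}
Condition on the noise orthogonal to $h$. Suppose that the resulting line
contains a path $B\in\cG$ with $|\fc(B^\circ)|\ge\exp(-K\log^4K)$. By
\eqref{eq:transversal}, all points $B\oplus\tau h$ of $\cG$ have
$|\tau-\tau_0|\le C\nu_K$ and share the same $B^\circ$. By uniqueness,
$F_{B\oplus\tau h}=F(\tau)$ at these points.

We use Cartan's estimate \cite[Chapter~I, Theorem~11]{Levin}: if $g(0)=1$
and $g$ is holomorphic with $|g|\le M$ for $|\tau|\le2e\varrho$, then, for
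$0<t<1$,
\[
 \log|g|\ge-\bigl(2+\log(3e/2t)\bigr)\log M
\]
on $|\tau|\le\varrho$ outside discs of total radius $4t\varrho$. Apply it
to $F(\tau_0+\cdot)/F(\tau_0)$ with $\varrho=C\nu_K$ and $t=K^{-2}$. By
Lemma~\ref{lem:F}, the bound on $F_B$ fails on this line with conditional
probability at most $K^{-b-1}$. Adding Proposition~\ref{prop:coefficient}
and summing over the labels gives a total probability $O(K^{-1})$.

For \eqref{eq:offsector}, condition instead on the noise orthogonal to the
constants. Adding a constant $t$ to the potential leaves $f$ and $A_J$
unchanged and adds $qt$ to $k'\cdot\varpi^\sharp-\lambda_p$, where
$q=[k']-1\ne0$. Within $\cG$ the parameter $t$ is bounded, and only
$p\le C\sqrt L$ matter. For given $q$ and $p$, at most $C|q|L^{b-2}$ vectors
$k'$ are relevant, by the progression argument of
Proposition~\ref{prop:divisors}. Each excludes an interval of length
$2K^{1/8-b}/|q|$. The total length is at most
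$CL^{b-1/2}K^{1/8-b}\le K^{-1/4}$.

A line that meets $\cG$ has conditional probability at least $c$ in
$2\cU\cap\{|f|<K\nu_K\}$. By \eqref{eq:transversal}, this set has
probability $O(\nu_K)$. Hence \eqref{eq:offsector} fails on $\cG$ with
probability $O(K^{-1/4}\nu_K)$, and the sum over the labels is
$O(K^{\eps-1/4})$. The Borel--Cantelli lemma completes the proof.
\end{proof}

\subsection{Completion of the proof}
\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Choose $\eps$ with $(1+\eps)/(b-\eps)<\beta$. Fix $B\in\cU\cap\cW_*$
satisfying Propositions~\ref{prop:divisors}, \ref{prop:existence}
and~\ref{prop:good}. Only countably many choices of $J$, $\eps$ and $\cU$
are needed, so a single event of probability one suffices.

\step{Step 1: choice of the resonance.}
For labels with $B\in\cG$ we have $k\cdot A_J\eta=K(c_*+o(1))$, where
$c_*=(e_2-e_1)\cdot A_J\eta/\Delta\ne0$. Given a small $\nu$, choose a
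dyadic $K$ with $|c_*|\nu/\nu_K\in[2^{-b-1},1/2]$.
Proposition~\ref{prop:existence}, applied to finitely many short intervals,
gives a label for which $f/(Kc_*\nu)\in[0.95,1.05]$. Then $B\in\cG$, and
$z_*=z_*(0)$ lies in $[0.9\nu,1.1\nu]$ by \eqref{eq:center}. The ball
\begin{equation}\label{eq:ball}
 |\xi-z_*\eta|\le e^{-L}
\end{equation}
is contained in $\Pi_\nu$, and $L\le\nu^{-\beta}$. From now on $\tau=0$ and
$z=z_*$, and $U,\varpi$ solve \eqref{eq:Galerkin}. Put
$P=z_*P(U,\overline U)\in\mathfrak B$. At $\mu_*$,
\[
 \gamma=|g_{12}|=z_*^r|F_B|\ge\exp(-K\log^7K)=e^{-o(L)}.
\]

\step{Step 2: a growing quasimode.}
We have $\gamma\le C\nu$ and, by Cauchy's estimate,
$\partial_\mu g_{ij}=O(\nu/\delta)=o(1)$. Hence
$\det S(\mu_*+x)=-x^2-\gamma^2+o(\gamma^2)$ for $|x|\le2\gamma$. By
Rouch\'e's theorem, $\cF_L$ has an eigenvalue $\mu_0$ with
$\Im\mu_0>\gamma/2$. Let $w$ be a unit eigenvector. The weighted Neumann
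series bounds its norm with weight $e^{s|k'|}$ by $Ce^{s|k|}$. Since
$|k|=o(L)$, removing the truncation gives
\begin{equation}\label{eq:quasimode}
 \norm{(\cD_\varpi+P-\mu_0)w}\le e^{-sL/2}.
\end{equation}

\step{Step 3: every torus is close to the truncated one.}
Let $\widehat U$ be an $s$-torus with actions $\xi$ in \eqref{eq:ball} and
frequencies $\widehat\varpi$. Its coefficients satisfy
$(k'\cdot\widehat\varpi-A)\widehat U_{k'}
=\kappa(|\widehat U|^2\widehat U)_{k'}$. The components $(e_a,j_a)$ give
$\widehat\varpi=\lambda_J+O(\nu)$. Use
Proposition~\ref{prop:divisors}(c) for $|k'|\le\log^2\nu$ and
\eqref{eq:torus} for larger $k'$. This yields
$\norm{\widehat U-U_\xi^0}_0\le C\nu^{3/2}$, and then, by
\eqref{eq:center},
\[
 \widehat\varpi=\lambda_J+A_J\xi+O(\nu^2)=\varpi^\sharp+O(\nu/K).
\]
Thus \eqref{eq:offsector} holds for $\widehat\varpi$, up to a factor $1/2$.
Let $U'$ be the part of $\widehat U$ with $[k']\ne1$. The corresponding
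part of $|\widehat U|^2\widehat U$ has norm at most $C\nu\norm{U'}_0$. Hence
\[
 \norm{U'}_0\le C\nu K^{b-1/8}\norm{U'}_0+e^{-sL},
\]
and so $\norm{U'}_0\le2e^{-sL}$.

It follows that the part of $z_*^{-1/2}\widehat U$ with $[k']=1$ and
$|k'|\le L$ solves \eqref{eq:Galerkin}, with complex conjugation in place
of $*$, up to an error $e^{-cL}$. This version of the fixed-point equation
is a contraction by the same estimates, and $U$ is its fixed point.
Therefore
\[
 \norm{\widehat U-\sqrt{z_*}U}_0+|\widehat\varpi-\varpi|\le e^{-cL}.
\]
Let $\widehat\cF$ be the linearized operator of $\widehat U$. Since $w$ is
supported in $|k'|\le L$, this bound and \eqref{eq:quasimode} give, with a
smaller $c>0$,
\begin{equation}\label{eq:close}
 \norm{\widehat\cF-\cD_{\widehat\varpi}-P}\le e^{-cL},\qquad
 \norm{(\widehat\cF-\mu_0)w}\le e^{-cL}.
\end{equation}

\step{Step 4: exponential instability.}
Apply Lemma~\ref{lem:similar} to $\cD_{\widehat\varpi}+P$ with
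$d=\delta/2$. Delete the Fourier coefficients of $Z$ with $|k'|>L$, at a
cost $e^{-sL}$. As $L\nu=o(\delta)$, the rest of $Z$ connects only equal or
linked sites. By Lemma~\ref{lem:links}(b), the resulting operator is block
diagonal. Its blocks of size one are real. Each other block has size at
most $2b$ and is a real scalar plus a matrix of norm at most one. There
are $O(L)$ such blocks up to translation in $k'$, and a translation only
adds a real scalar.

The eigenvalues of all blocks therefore have $O(L)$ distinct imaginary
parts. Choose $y\in(0,\gamma/2)$ at distance at least $c\gamma/L$ from
them. By Cramer's rule, the resolvent of the block operator on the line
$\Im\mu=y$ is bounded by $(CL/\gamma)^{2b}=e^{o(L)}$. By \eqref{eq:close}
and a Neumann series, $\norm{(\widehat\cF-\mu)^{-1}}\le e^{o(L)}$ on this
line.

Suppose that $\widehat U$ is not exponentially unstable. Then the resolvent
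is holomorphic and bounded for $\Im\mu\ge y$, and the maximum principle for
a half-plane gives $\norm{(\widehat\cF-\mu_0)^{-1}}\le e^{o(L)}$. This
contradicts the second estimate in \eqref{eq:close}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
Let $J=\{j\}$ and $B\in\cW_*$. Since $\lambda_j$ is simple, the
implicit-function theorem gives, for every small $\xi>0$, a real solution
of $\varpi\varphi=A\varphi+\kappa\varphi^3$ with
$(\varphi,\phi_j)=\sqrt\xi$. It satisfies
$\varphi=\sqrt\xi\phi_j+O(\xi^{3/2})$ in $H^1_0$ and
$\varpi=\lambda_j+O(\xi)$. Thus $e^{-i\theta}\varphi$ is an $s$-torus.

In the rotating frame its linearization is the restriction of $\cF$ to
sector zero, with diagonal entries $\pm(\lambda_p-\varpi)$. By
Proposition~\ref{prop:known}, these entries are uniformly separated, apart
from the two with $p=j$. Lemma~\ref{lem:similar}, with a small fixed $d$,
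conjugates this operator to the direct sum of a real diagonal operator and
a small $2\times2$ block. That block has the eigenvalue zero, because
$(\varphi,-\varphi)$ lies in the kernel. Exchanging the two components
shows that the spectrum is symmetric under $\mu\mapsto-\mu$, so the block
has no other eigenvalue. It describes the action and the angle, and the
torus is linearly stable. This also proves (i) for $b=1$.
\end{proof}

\section{Discussion}
\paragraph{The class of tori.}
Part (ii) concerns tori that are analytic on a strip of fixed, arbitrarily
small width, as the KAM tori of \cite{DJY} and of part (i) are. No
symmetry, Diophantine condition or reducibility is assumed. The proof does
not cover tori whose width of analyticity shrinks rapidly with $\nu$.

\paragraph{Existence without stability.}
The exponent $1/b$ is sharp for linearly stable tori. We do not decide
whether unstable tori exist over the ball \eqref{eq:ball}, and the set of
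actions that carry no torus at all may be smaller than the set measured
here.

\paragraph{Finer asymptotics.}
The threshold $\nu_0$ depends on the path, and we have not estimated its
distribution. The $o(1)$ in the exponent is also left undetermined.

\end{document}
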